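\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\reg}{reg}

\begin{document}
\title{Optimal regularity and universal potential estimates for $p$ close to $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the limit as $p\to1$ of the optimal order of smoothness of $p$-harmonic functions in $\RR^n$. It is infinite for $n\le7$, and for $n\ge8$ it equals
$\frac12\big(n-1-\sqrt{n^2-10n+17}\big)\in(2,3]$.
Below this order the Schauder estimates hold for $-\Delta_pu=f$, across the critical set, once $p$ is close enough to $1$. In particular, for such $p$ and in every dimension, solutions with H\"older continuous data are of class $C^2$, and the universal gradient potential estimate of Nguyen and Phuc holds for all H\"older exponents less than $1$.
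\end{abstract}

\tableofcontents

\section{Introduction and main results}

This paper deals with the singular $p$-Laplace equation
\begin{equation}\label{eq}
-\Delta_pu:=-\dv(|\nabla u|^{p-2}\nabla u)=\mu,\qquad 1<p<2,
\end{equation}
in a bounded open set $\Omega\subset\RR^n$, $n\ge2$, where $\mu$ is a function or a finite signed measure.

Potential estimates for \eqref{eq} go back to Kilpel\"ainen and Mal\'y \cite{KM}. Gradient bounds in the singular case are due to Duzaar and Mingione \cite{DM} for $p>2-\frac1n$, and they now reach every $p>1$; see \cite{DZ,NP1}. Kuusi and Mingione \cite{KuM} placed such bounds in one scale of \emph{universal} estimates, which also control the oscillations of $u$ and $\nabla u$. Nguyen and Phuc \cite{NP} carried this scale over to $1<p\le2-\frac1n$. The scale ends at an unspecified exponent $\beta_0$, which comes from the following form of the $C^{1,\beta}$ theory of \cite{Ur,DiB,Le,To}; see \cite{DZ} and \cite[Lemma 1.2]{NP}. We write $Q_r(x)=x+(-r,r)^n$ and $\kappa=(p-1)^2/2$.

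\begin{lemma}\label{decay}
There is $\beta_0=\beta_0(n,p)>0$ such that every $p$-harmonic function $v$ in $Q_R=Q_R(x_0)$ satisfies, for $0<r\le R$,
\begin{equation}\label{excess}
\inf_{\mathbf q\in\RR^n}\Big(\fint_{Q_r}|\nabla v-\mathbf q|^\kappa dx\Big)^{\frac1\kappa}\lesssim\Big(\frac rR\Big)^{\beta_0}\inf_{\mathbf q\in\RR^n}\Big(\fint_{Q_R}|\nabla v-\mathbf q|^\kappa dx\Big)^{\frac1\kappa}.
\end{equation}
\end{lemma}

The reach of the theory thus depends on an old question: how smooth are $p$-harmonic functions? For noninteger $k$ let $C^k=C^{\lfloor k\rfloor,k-\lfloor k\rfloor}$, and let $k(n,p)$ be the supremum of those $k$ for which all $p$-harmonic functions of $n$ variables are locally $C^k$. In the plane, Iwaniec and Manfredi \cite{IM} used the hodograph transform to show that
\[
k(2,p)=\frac16\Big(7+\frac1{p-1}+\sqrt{1+\frac{14}{p-1}+\frac1{(p-1)^2}}\Big),\qquad p\neq2 .
\]
For $n\ge3$ there are perturbative results near $p=2$ (see, e.g., \cite{PRS}) and integral estimates of second order (see \cite{CM} and the recent paper \cite{DKM}). To our knowledge, neither the continuity nor the boundedness of second derivatives has been established for any $n\ge3$ and any $p\le2-\frac1n$.

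We answer the question in the limit $p\to1$. Set
\begin{equation}\label{kn}
k_n:=\infty\quad\text{if }n\le7,\qquad k_n:=\frac{n-1-\sqrt{n^2-10n+17}}2\quad\text{if }n\ge8.
\end{equation}
For $n\ge8$ this is the smaller root of $k(n-1-k)=2(n-2)$. We have $k_8=3$, and $k_n>2$ for all $n$. Our first result is a Schauder theory up to the order $k_n$.

\begin{theorem}\label{schauder}
Let $k\in(2,k_n)$ be a noninteger. There is $p_0=p_0(n,k)>1$ such that the following holds for $1<p\le p_0$. If $u\in W^{1,p}(B_2)$ solves $-\Delta_pu=f$ with $f\in C^{k-2}(B_2)$, then $u\in C^k_{\rm loc}(B_2)$ and
\[
\|\nabla u\|_{C^{k-1}(B_{1/2})}\lesssim\|\nabla u\|_{L^\infty(B_1)}+\|f\|_{C^{k-2}(B_1)}^{\frac1{p-1}}.
\]
The implicit constant depends only on $n,p$ and $k$.
\end{theorem}

The restriction $k<k_n$ cannot be relaxed, so the behavior of the equation does change in dimension $8$.

\begin{theorem}\label{sharp}
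For every $n\ge2$ we have $\lim_{p\to1^+}k(n,p)=k_n$.
\end{theorem}

Theorem \ref{schauder} also removes the threshold from the universal gradient estimate \cite[Theorem 1.6]{NP}. Let ${\bf I}^R_\sigma(|\mu|)(x)=\int_0^Rt^{\sigma-n}|\mu|(Q_t(x))\frac{dt}t$.

\begin{theorem}\label{universal}
There is $p_0=p_0(n)>1$ such that \eqref{excess} holds with $\beta_0=1$ whenever $1<p\le p_0$. For these $p$, let $u\in C^1(\Omega)$ solve \eqref{eq}, let $Q_R(x_0)\subset\Omega$, and let $\bar\alpha<1$. Then for $x,y\in Q_{R/4}(x_0)$ and $\alpha\in[0,\bar\alpha]$,
\begin{align*}
|\nabla u(x)-\nabla u(y)|&\lesssim\Big[{\bf I}^R_{1-\alpha}(|\mu|)(x)+{\bf I}^R_{1-\alpha}(|\mu|)(y)\Big]^{\frac1{p-1}}|x-y|^\alpha\\
&\qquad+\Big(\fint_{Q_R(x_0)}|\nabla u|^\kappa dx\Big)^{\frac1\kappa}\Big(\frac{|x-y|}R\Big)^\alpha,
\end{align*}
with a constant depending on $n,p,\bar\alpha$ and ${\rm diam}(\Omega)$.
\end{theorem}

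These results rest on a curvature estimate for level sets that is uniform as $p\to1$. For a function $v$, at points where $\nabla v\ne0$, we put
\begin{equation}\label{defN}
\ep=p-1,\quad\rho=|\nabla v|,\quad\nu=\frac{\nabla v}\rho,\quad \cN=\big(|D\nu|^2+\ep(\partial_\nu\log\rho)^2\big)^{1/2}.
\end{equation}

\begin{theorem}\label{curv}
Let $0<\gamma<k_n-1$. There are $p_0>1$ and $C$, depending only on $n$ and $\gamma$, with the following property. If $1<p\le p_0$ and $v$ is $p$-harmonic in $B_1\subset\RR^n$ with $|\nabla v|\le1$, then
\[
\rho^{1/\gamma}\cN\le C\qquad\text{in }B_{1/2}\cap\{\nabla v\neq0\}.
\]
In particular, $|\nabla v|^{1/\gamma}$ is Lipschitz in $B_{1/2}$ with constant $C/\sqrt{p-1}$.
\end{theorem}

It is known that $p$-harmonic functions approximate functions of least gradient \cite{Ju} and, after taking logarithms, the inverse mean curvature flow \cite{Mo}. We use a limit on a different scale, keeping only the levels $\sqrt\ep\,\tau$ with $\tau$ bounded. After a blow-up these level sets collapse onto one area-minimizing hypersurface $\Sigma$, with second fundamental form $A$, and the length of the gradient converges to a solution of
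\begin{equation}\label{limit}
(\Delta_\Sigma+|A|^2)\frac1\rho=\rho_{\tau\tau}.
\end{equation}
If $\Sigma$ is not flat, we get a contradiction from the decay of positive supersolutions of the Jacobi equation. This step follows Simon \cite{Si2}, who found the exponent $k_n-1$ in the growth of entire minimal graphs. If $\Sigma$ is flat, we prove a Liouville theorem for \eqref{limit}. The main difficulty is that \eqref{limit} holds at first only where $\rho>0$. We exclude zeros by approximating the level sets with surfaces of bounded mean curvature and then using a two-point maximum principle in the manner of Ishii and Lions \cite{IL}.

\section{Level sets and minimizing boundaries}

In this section and in Section \ref{seccurv} we work in $\RR^{n+1}$, with points $X=(x,z)$ and balls $\BB_r$. Balls of $\RR^n$ are denoted by $B_r$. Linear elliptic estimates are taken from \cite{GT}, and we always assume $\ep\le\frac12$.

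Let $U$ be a smooth $p$-harmonic function without critical points. In the notation \eqref{defN} its equation reads
\begin{equation}\label{geom}
\dv(\rho^\ep\nu)=0,\qquad\text{or}\qquad\dv\nu+\ep\,\partial_\nu\log\rho=0.
\end{equation}
If $A$ and $\nabla_T$ are the second fundamental form and the tangential gradient of the level sets, then
\begin{equation}\label{Nsplit}
\cN^2=|A|^2+|\nabla_T\log\rho|^2+\ep(\partial_\nu\log\rho)^2\ge\ep|\nabla\log\rho|^2 .
\end{equation}
We write $\cM\varphi=\dv(\nabla\varphi/W)$, where $W=\sqrt{1+|\nabla\varphi|^2}$. On functions of $(x,\tau)$, the operators $\nabla$, $\dv$ and $\Delta$ act in $x$ only.

\begin{lemma}\label{stack}
Let $s>0$. There is $c=c(n,s)>0$ such that the following holds for $\ep\le c$. Suppose that $\cN\le2\rho^{-s}$ in $\BB_1$, $U(0)=0$, $\rho(0)=1$ and $|\nu(0)-e_{n+1}|\le\frac14$. Then there is a smooth function $\varphi$ on $B_c\times(-c,c)$ with $\varphi(0,0)=0$ and
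\[
U(x,\varphi(x,\tau))=\sqrt\ep\,\tau,
\]
on whose graphs $\frac12\le\rho\le2$ and $|\nu-e_{n+1}|\le\frac12$. Regard $\rho$ as a function of $(x,\tau)$. Then $\nabla\varphi$ and $\rho$ have bounds of all orders that do not depend on $U$ or $\ep$, and
\begin{equation}\label{graph}
\varphi_\tau=\sqrt\ep\,\frac W\rho,\qquad\cM\varphi=\sqrt\ep\,\rho_\tau-\ep\,\frac{\nabla\varphi\cdot\nabla\log\rho}W.
\end{equation}
Along a sequence with $\ep\to0$, a subsequence of the graphs converges smoothly to a minimal graph $S$ independent of $\tau$, and $\rho$ converges smoothly to a solution of \eqref{limit} on $S\times(-c,c)$. Moreover, $\cN^2\to|A|^2+|\nabla_S\log\rho|^2+\rho_\tau^2$.
\end{lemma}

\begin{proof}
The implicit function theorem gives $\varphi$ near $(0,0)$, together with the first identity in \eqref{graph}. As long as the stated bounds for $\rho$ and $\nu$ hold, the $x$-derivatives of $(\nu,\log\rho)$ are tangential derivatives, and the $\tau$-derivative is $\varphi_\tau\partial_z$. By \eqref{Nsplit} all of them are bounded by $C\cN\le C$. Hence $\varphi$ continues to a cylinder of fixed size, on which $\nabla\varphi$ and $w:=\varphi_\tau/\sqrt\ep$ are uniformly Lipschitz. The second identity follows from \eqref{geom}, because $\dv\nu=-\cM\varphi$ and
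$\partial_\nu=-W^{-1}\nabla\varphi\cdot\nabla+\ep^{-1/2}\rho\,\partial_\tau$.

This identity is the Euler--Lagrange equation of $\iint W^pw^{-\ep}dx\,d\tau$. Differentiating it, we see that $w$ and the components of $\nabla\varphi$ solve a linear equation in divergence form in $(x,\tau)$, with the symmetric coefficients
\begin{gather*}
a^{il}=\frac{W^{p-2}}{w^{\ep}}\Big(\delta_{il}-(2-p)\frac{\varphi_i\varphi_l}{W^2}\Big),\\
a^{i\tau}=-\sqrt\ep\,\frac{W^{p-2}\varphi_i}{w^p},\qquad a^{\tau\tau}=\frac{W^p}{w^{p+1}}.
\end{gather*}
These are uniformly elliptic for small $\ep$, and they are smooth functions of $(\nabla\varphi,w,\sqrt\ep)$. Repeated use of the Schauder estimates gives bounds of all orders on a smaller cylinder.

Finally, differentiate the second identity in \eqref{graph} in $\tau$, divide by $\sqrt\ep$, and let $\ep\to0$. The linearization of $\cM$ at a minimal graph, applied to $w$, equals $(\Delta_S+|A|^2)(w/W)$. Since $w/W=1/\rho$, we obtain \eqref{limit}. The limit of $\cN$ is read off from \eqref{Nsplit}.
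\end{proof}

Suppose now that $\cN\le2\rho^{-s}$ in $\BB_r(Y)$ and that $M:=\rho(Y)\ge r^{1/s}$. After a rotation, the lemma applies to $(U(Y+r\,\cdot)-U(Y))/(Mr)$. We call the resulting family of graphs the \emph{stack of size $r$ at $Y$}, and its members \emph{sheets}. The sheets lie over a disc of radius $cr$, within $C\sqrt\ep\,r$ of each other. There is one sheet for each level $t$ with $|t-U(Y)|<cMr\sqrt\ep$. On the sheets we have $M/2\le\rho\le2M$ and $|A|\le C/r$. Equations \eqref{graph} and \eqref{limit} are invariant under this rescaling.

Next we list what we need about sets $E\subset\RR^m$ that locally minimize perimeter in all of $\RR^m$. Their boundaries $\partial E$, understood as supports of the perimeter measures, are called \emph{minimizing boundaries}. The regular part is denoted by $\reg\partial E$.

\begin{itemize}
\item[(M1)] \cite[Chapter 9]{Gi}. Suppose that for each $R$ we have $P(E_j;\BB_R)\le(1+o(1))P(F;\BB_R)+o(1)$ whenever $F\triangle E_j\Subset\BB_R$. Then a subsequence converges in $L^1_{\rm loc}$ to a minimizing set, and the perimeter measures converge as well.

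\item[(M2)] \cite{Gi}, \cite[Part III]{Ma}. The singular set has dimension at most $m-8$, and minimizing cones are flat if $m\le7$. A point with a flat tangent cone is regular, and a minimizing boundary with a flat tangent cone at infinity is flat. Suppose that sets $F_j$ satisfy $P(F_j)\le P(F)+\Lambda|F\triangle F_j|$ for all compact perturbations $F$ in a ball, and converge in $L^1$ to a minimizing set. Then near its regular points the $\partial F_j$ are graphs converging in $C^1$. The convergence is smooth if $\Lambda=0$.

\item[(M3)] \cite{BG,Si1}. The regular part of a minimizing boundary is connected. In particular, a minimizing boundary that contains a hyperplane is equal to it. Two nested minimizing sets whose boundaries meet are equal.

\item[(M4)] \cite{BG}. If $0\in\partial E$ and $V>0$ is superharmonic on $\reg\partial E$, then $\fint_{\partial E\cap\BB_R}V\le C(m)\inf_{\partial E\cap\BB_R}V$.

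\item[(M5)] \cite{Ss,Si2,Zh}. Let $\mathcal C\subset\RR^m$ be a nonflat minimizing cone and let $\lambda<m-2$. The regular part of its link contains a relatively compact smooth domain $G$ whose first Dirichlet eigenfunction $\chi>0$ satisfies $(\Delta_G+|A|^2)\chi=\lambda'\chi$ with $\lambda'>\lambda$.
\end{itemize}

The following lemma combines De Giorgi's splitting argument \cite{DG} with a version of the decay estimate of \cite{Si2}. We give a proof in the form we need.

\begin{lemma}\label{jacobi}
Let $E\subset\RR^{n+1}$ be minimizing, with $E+te_{n+1}\subset E$ for $t>0$. Suppose that $\Sigma=\partial E\ni0$ is not flat, and let $0<\gamma<k_n-1$. Then there is no lower semicontinuous $V:\reg\Sigma\to(0,\infty]$, $V\not\equiv\infty$, such that $(\Delta_\Sigma+|A|^2)V\le0$ in the viscosity sense and $V\ge c(1+|X|)^{-\gamma}$ for some $c>0$.
\end{lemma}

\begin{proof}
Every tangent cone of $\Sigma$ at infinity is nonflat. On its regular part the last component of the inner normal is a nonnegative Jacobi field, homogeneous of degree $0$. By (M5) it cannot be positive, so by (M3) it vanishes. Thus the cone is $\mathcal C\times\RR$, where $\mathcal C\subset\RR^n$ is a nonflat minimizing cone. This is impossible for $n\le7$, so let $n\ge8$.

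Suppose that $V$ exists, and fix $\gamma<\gamma'<a<k_n-1$. Then $a(n-3-a)<n-2$. Let $m(R)=\inf_{\Sigma\cap\BB_R}V$. Since $R^{\gamma'}m(R)\to\infty$, there are $R_i\to\infty$ with $R^{\gamma'}m(R)\ge\frac12R_i^{\gamma'}m(R_i)$ for all $R\ge R_i$. We may assume that $\Sigma/R_i\to\mathcal C\times\RR$. The lower relaxed limit $V_\infty$ of $V(R_i\,\cdot)/m(R_i)$ is a viscosity supersolution of the Jacobi equation on $\reg\mathcal C\times\RR$, and
\[
V_\infty(X)\ge\tfrac12|X|^{-\gamma'}\qquad\text{for }|X|>1.
\]
By (M4), $V_\infty$ is finite on a dense subset of $(\reg\mathcal C\times\RR)\cap\BB_1$.

Take $G$ and $\chi$ from (M5) with $\lambda=a(n-3-a)$. Write $r=|x|$ and $b=n-2-2a>1$. For $\eta>0$ and large $R$, set
\[
\zeta=r^{-a}\chi\,Y,\qquad Y=1+\frac2{R^2}\Big(\frac{r^2}{1+b}-z^2\Big)-\eta\,r^{1-b}.
\]
As $Y_{rr}+\frac brY_r+Y_{zz}=0$, the Jacobi operator sends $\zeta$ to $(\lambda'-\lambda)r^{-2}\zeta$. Hence $\zeta/V_\infty$ has no positive interior maximum in the region $\{x/r\in G,\ 0<r<R,\ |z|<R\}$. Moreover, $\zeta\le0$ for small $r$, for $|z|=R$, and for $x/r\in\partial G$. A positive maximum therefore lies on $\{r=R\}$, which gives $\zeta\le CR^{\gamma'-a}V_\infty$. Letting $\eta\to0$ and $R\to\infty$, we find $V_\infty=\infty$ wherever $x/r\in G$. This is a contradiction.
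\end{proof}

\section{Harnack and Liouville type theorems}

This section concerns the flat case of \eqref{limit},
\begin{equation}\label{flat}
\Delta\frac1\rho=\rho_{\tau\tau},\qquad(x,\tau)\in\RR^n\times\RR.
\end{equation}
The equation is invariant under $\rho\mapsto M^{-1}\rho(Rx,\pm MR\tau)$. In the first lemma, $h(\cdot,\tau)$ plays the role of the rescaled height of the level set $\tau$.

\begin{lemma}\label{hopf}
Let $\rho\ge0$ be continuous in $B_r\times(-r,r)$ and smooth where it is positive. Let $h$ be measurable, and put $D(x,\tau,\tau')=h(x,\tau')-h(x,\tau)$. Assume that
\begin{itemize}
\item[(i)] $|h|\le L_0$ a.e.;
\item[(ii)] $h_\tau\ge1/(\rho+\eta)$ in the sense of distributions, for every $\eta>0$;
\item[(iii)] where $\rho(x,\tau)\rho(x,\tau')>0$, the function $D$ agrees a.e.\ with a smooth function, and
\[
D_{\tau'}=\frac1{\rho(x,\tau')},\quad D_\tau=-\frac1{\rho(x,\tau)},\quad\Delta D=\rho_\tau(x,\tau')-\rho_\tau(x,\tau).
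\]
\end{itemize}
Then $\rho(0,0)\ge c(n,r,L_0)>0$.
\end{lemma}

\begin{proof}
Let $L=8L_0/r^2$, $\beta=9nL$ and $\omega(\sigma)=\beta^{-1}\log(1+K\sigma)$, where $K$ is defined by $K\beta^{-1}e^{-2\beta L_0}=1+Lr$. Note that $\omega''=-\beta(\omega')^2$, and that $\omega'\ge1+Lr$ wherever $\omega\le2L_0$. We claim that
\[
\Phi:=D-\omega(\tau'-\tau)-L(|x|^2+\tau^2+\tau'^2)\le0\quad\text{a.e.\ in }\{\tau<\tau'\}.
\]

Suppose instead that $\Phi_0=\operatorname{ess\,sup}\Phi>0$. There is a point $(x,\tau,\tau')$, with $\tau\le\tau'$ and $|x|,|\tau|,|\tau'|\le r/2$, in every neighborhood of which the essential supremum is $\Phi_0$. If $\rho(x,\tau')=0$, then by (ii) a small fixed increase of $\tau'$ raises $\Phi$ by a fixed amount a.e.\ near this point. This is impossible, so $\rho(x,\tau')>0$. Decreasing $\tau$ shows in the same way that $\rho(x,\tau)>0$.

Thus $\Phi$ is smooth near the point and has a positive maximum there. In particular $\tau<\tau'$ and $\omega(\tau'-\tau)\le2L_0$. The conditions for a maximum in $\tau'$ give, at $(x,\tau')$,
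\[
\frac1\rho=\omega'+2L\tau'\le2\omega',\qquad-\frac{\rho_\tau}{\rho^2}\le\omega''+2L\le-\frac\beta2(\omega')^2 .
\]
Hence $\rho_\tau(x,\tau')\ge\beta/8$. Likewise $\rho_\tau(x,\tau)\le-\beta/8$. It follows that $\beta/4\le\Delta D\le2nL$, contrary to the choice of $\beta$.

By the claim, (ii), and the continuity of $\rho$,
\[
\int_0^\sigma\frac{d\tau}{\rho(0,\tau)+\eta}\le\omega(\sigma)+L\sigma^2 .
\]
Dividing by $\sigma$ and letting $\sigma\to0$ and then $\eta\to0$, we get $\rho(0,0)\ge\beta/K$.
\end{proof}

For positive solutions this leads to an inequality of Harnack type.

\begin{lemma}\label{harnack}
For each $\eta\in(0,1)$ there is $c=c(n,\eta)\in(0,1)$ with the following property. If $0<\rho\le1$ is a smooth solution of \eqref{flat} in $B_4\times(-1,1)$, and $\rho(x_0,0)\ge\eta$ for some $x_0\in B_1$, then $\rho\ge c$ in $B_1\times(-c,c)$.
\end{lemma}

\begin{proof}
Constants may depend on $n$ and $\eta$. Let $K_i\subset\RR^{n+1}$ be the cube with center $(x_0,0)$ and half side $r_i=4^{-i}/\sqrt n$, and let $M_i=\sup_{K_i}\rho\in[\eta,1]$. Given $\sigma>0$, there is $i\le1/\sigma$ with $M_i-M_{i+1}\le\sigma$. Equation \eqref{flat} reads $\dv(\rho^{-2}\nabla\rho)+\rho_{\tau\tau}=0$. Therefore
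\[
w=\min\{M_i-\rho,\eta/2\}+\sigma
\]
is a positive supersolution in $K_i$ of the uniformly elliptic equation obtained on replacing $\rho^{-2}$ with $\max\{\rho,\eta/2\}^{-2}$. The weak Harnack inequality and the logarithmic Caccioppoli inequality give
\[
\fint_{K_{i+1}}w\le C\sigma,\qquad r_i\fint_{K_{i+1}}|\partial_\tau\log w|\le C,
\]
with $C$ independent of $\sigma$. So $w\le C'\sigma$ on some segment $\{x_1\}\times(-r,r)$, where $r=r_{i+1}$ and $x_1\in B_2$. We fix $\sigma$ with $C'\sigma<\eta/2$. Then $\rho\ge\eta/2$ on this segment, and $r\ge c$.

Let $\zeta\in C_c^\infty(-r,r)$ be a cutoff function equal to $1$ on $(-r/2,r/2)$. The positive function $V(x)=\int\zeta/\rho\,d\tau$ satisfies $V(x_1)\le C$ and $|\Delta V|=|\int\rho\,\zeta''d\tau|\le C$. By Harnack's inequality, $V\le C$ in $B_3$. Now Lemma \ref{hopf} applies with $h=\int_0^\tau\rho^{-1}$ around each point of $B_1\times(-r/4,r/4)$.
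\end{proof}

\begin{lemma}\label{barrier}
Let $b,\eta\in(0,1)$. Let $0\le\rho\le1$ be continuous in $\overline B_1\times[0,1]$, and a smooth solution of \eqref{flat} where it is positive. If $\rho(\cdot,0)\le\eta^b$, then $\rho\le C(n,b)(\tau+\eta)^b$ in $B_{1/2}\times[0,1]$.
\end{lemma}

\begin{proof}
Let $K$ be the maximum of $(1-|x|^2)(\tau+\eta)^{-b}\rho$. If $K>1$, it is attained at an interior point. There $\rho$ is touched from above by $K(\tau+\eta)^b/(1-|x|^2)$, so that
\[
-\frac{2n}{K(\tau+\eta)^b}\le\Delta\frac1\rho=\rho_{\tau\tau}\le-Kb(1-b)(\tau+\eta)^{b-2}.
\]
Hence $K^2b(1-b)\le8n$.
\end{proof}

\begin{theorem}\label{liouville}
Let $\rho\ge0$ be continuous in $\RR^n\times\RR$, and a smooth solution of \eqref{flat} where it is positive. Suppose that $\rho(0,0)=1$, that each $\rho(\cdot,\tau)$ is either positive everywhere or identically zero, and that for some $\gamma>0$
\begin{equation}\label{growth}
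\rho(x,\tau)\le C\big(1+|x|^\gamma+|\tau|^{\frac\gamma{1+\gamma}}\big).
\end{equation}
Then $\rho\equiv1$.
\end{theorem}

\begin{proof}
Write $Z(R,M)=B_R\times(-MR,MR)$. By \eqref{growth} there is $C_0$ such that $\rho\le M_R:=C_0R^\gamma$ in $Z(2R,M_R)$ for all $R\ge1$. Fix $b<1$ with $b(1+2\gamma)>2\gamma$. Then also $b(1+\gamma)>\gamma$.

If $\rho(\cdot,\tau_1)\equiv0$, then Lemma \ref{barrier}, rescaled and with $\eta\to0$, gives
\[
1=\rho(0,0)\le CM_R\Big(\frac{|\tau_1|}{M_RR}\Big)^b
\]
for large $R$. The right-hand side tends to $0$. Thus $\rho>0$ everywhere.

We claim that there are $\vartheta,\eta_0\in(0,1)$ such that, for $M>1/\eta_0$,
\begin{equation}\label{step}
\rho\le M\ \text{ in }Z(R,M)\quad\Longrightarrow\quad\rho\le\vartheta^{2\gamma}M\ \text{ in }Z(\vartheta R,\vartheta^{2\gamma}M).
\end{equation}
To see this, rescale to $R=4$ and $M=1$, so that the value at the origin is less than $\eta_0$. Let $\eta=4\vartheta^{1+2\gamma}$, and let $\eta_0=c(n,\eta^b)$ be given by Lemma \ref{harnack}. Then $\rho(\cdot,0)\le\eta^b$ in $B_1$. By Lemma \ref{barrier}, $\rho\le C\vartheta^{b(1+2\gamma)}$ in $B_{1/2}\times(-\eta,\eta)$. This proves \eqref{step} if $\vartheta\le\frac18$ is small enough.

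Start from $(R,M_R)$ and iterate \eqref{step} until $M\le1/\eta_0$. The last value of $M$ is at least $\rho(0,0)=1$, so the last radius is at least $c\sqrt R$. Letting $R\to\infty$ gives $\rho\le1/\eta_0$ everywhere. Lemma \ref{harnack}, applied at all large scales, then gives $\inf\rho>0$. Thus $\rho$ is a bounded entire solution of a uniformly elliptic equation in divergence form, and it is constant.
\end{proof}

\section{Proof of Theorem \ref{curv}}\label{seccurv}

\begin{proof}[Proof of Theorem \ref{curv}]
Let $s=1/\gamma$. We divide the proof into six steps.

\medskip\noindent\emph{Step 1: regularization and blow-up.}
Let $v_\eta$ minimize $\int_{B_1}(\eta^2+|\nabla v_\eta|^2)^{p/2}dx$ with the boundary values of $v$. These functions are smooth and converge to $v$ in $C^1_{\rm loc}$ as $\eta\to0$; see \cite{DiB,Le}. By the Schauder estimates, the convergence is smooth where $\nabla v\ne0$. As in \cite{ES}, we add a variable. The function
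\[
U(x,z)=v_\eta(x)+\eta z
\]
is smooth and $p$-harmonic in $n+1$ variables, and $U_z>0$. It therefore suffices to prove that, for small $\ep$,
\begin{equation}\label{apriori}
(1-|X|)\rho^s\cN\le C\quad\text{in }\BB_1
\end{equation}
whenever $U$ is smooth and $p$-harmonic near $\overline\BB_1$, with $U_z>0$ and $\rho\le1$. The Lipschitz bound in the theorem then follows from \eqref{Nsplit}.

If \eqref{apriori} fails, there are $\ep_j\le4^{-j}$ and solutions for which the left-hand side has a maximum larger than $j$. Move the maximum point to the origin, and rescale the variables and the function so that $\rho=\cN=1$ there. Since $\rho\le1$ before the rescaling, we obtain $p_j$-harmonic functions $U_j$, increasing in $z$, and radii $R_j\ge j/2$ with
\begin{equation}\label{blow}
U_j(0)=0,\qquad\rho_j(0)=\cN_j(0)=1,\qquad\cN_j\le2\rho_j^{-s}\ \text{ in }\BB_{R_j}.
\end{equation}
We put $\theta_j=U_j/\sqrt{\ep_j}$, and we pass to subsequences without relabeling.

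\medskip\noindent\emph{Step 2: the limit hypersurface.}
By \eqref{Nsplit} and \eqref{blow}, $\rho_j^s\le1+2s|X|/\sqrt{\ep_j}$. Hence $\rho_j^{\ep_j}\le1+o(1)$ on bounded sets. Call a sequence of levels $t_j$ \emph{good} if, for every $R$,
\[
e_j(t_j,R)\to0,\qquad\text{where }e_j(t,R)=\int_{\{\theta_j=t\}\cap\BB_R}(1-\rho_j^{\ep_j})_+\,d\cH^n .
\]
The coarea formula gives
\[
\int_\RR e_j(t,R)\,dt=\ep_j^{-1/2}\int_{\BB_R}\rho_j(1-\rho_j^{\ep_j})_+\,dX\le\sqrt{\ep_j}\,|\BB_R|,
\]
which is summable in $j$. So for any sequence $t_j$, the sequence $t_j+\tau$ is good for a.e.\ $\tau$.

Let $t_j$ be good and $E_j=\{\theta_j>t_j\}$. The field $\rho_j^{\ep_j}\nu_j$ is divergence free. Thus, if $F\triangle E_j\Subset\BB_R$,
\[
P(E_j;\BB_R)\le o(1)+\int_{\partial E_j\cap\BB_R}\rho_j^{\ep_j}d\cH^n\le o(1)+(1+o(1))P(F;\BB_R),
\]
and (M1) applies. Fix a good constant level $\tau_*$ in the stack of size $1$ at the origin. We may assume that $\{\theta_j>\tau_*\}$ converges to a minimizing set $E$. It satisfies $E+te_{n+1}\subset E$ for $t>0$. By the convergence of the perimeter measures, $\Sigma=\partial E$ contains the limit of the sheets. In particular $0\in\Sigma$.

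Now suppose that $Y_j\to Y\in\Sigma$ and $\rho_j(Y_j)\ge r^\gamma$ for a fixed $r>0$. We claim that
\begin{equation}\label{same}
\parbox{0.83\textwidth}{every limit $S$ of the stacks of size $r$ at $Y_j$ lies in $\reg\Sigma$, and for good levels $t_j$ in these stacks, $\{\theta_j>t_j\}\to E$ with convergence of the perimeter measures.}
\end{equation}
Indeed, a subsequential limit $E'$ of $\{\theta_j>t_j\}$ is minimizing, is nested with $E$, and has $Y\in S\subset\partial E'$. So $E'=E$ by (M3). At points of $S$ the tangent cones of $\Sigma$ contain a hyperplane, so these points are regular.

Near $S$, the sheet of a good level accounts for all of the limit perimeter. The rest of that level set therefore has area $o(1)$ there, and on the sheet $\nu_j$ converges to the inner normal of $E$. We refer to this as \emph{multiplicity one}.

\medskip\noindent\emph{Step 3: $\Sigma$ is flat.}
Suppose not, and let
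\[
\bar\rho(Y)=\limsup_{j\to\infty,\ X\to Y}\rho_j(X),\qquad Y\in\Sigma .
\]
This function is upper semicontinuous, and $\bar\rho(0)\ge1$. If $\bar\rho(Y)>r^\gamma$, then by \eqref{same} the set $\Sigma$ contains a graph of radius $cr$, centered at $Y$, with $|A|\le C/r$. If this happened with $r/(1+|Y|)\to\infty$, we could rescale by the length $\sqrt{r(1+|Y|)}$ and find a tangent cone at infinity containing a hyperplane. By (M3) and (M2), $\Sigma$ would be flat. Hence $\bar\rho\le C(1+|Y|)^\gamma$.

If $\bar\rho(Y)>0$, choose a subsequence and points $Y_j\to Y$ with $\rho_j(Y_j)\to\bar\rho(Y)$. The stacks at $Y_j$ give a smooth solution $\rho$ of \eqref{limit} near $(Y,0)$, with $\rho(X,\tau)\le\bar\rho(X)$ and equality at $(Y,0)$. Thus $\rho_{\tau\tau}(Y,0)\le0$, and $1/\rho(\cdot,0)$ touches $1/\bar\rho$ from above at $Y$. This shows that $V=1/\bar\rho$ is a viscosity supersolution of the Jacobi equation, contrary to Lemma \ref{jacobi}.

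The monotonicity in $z$ is no longer needed. We rotate coordinates so that $E=\{z>0\}$.

\medskip\noindent\emph{Step 4: the limit of the gradients.}
For each $R$ there is $M$ such that, for large $j$,
\begin{equation}\label{linear}
\rho_j\le M(1+|\theta_j|)\qquad\text{in }\overline\BB_R .
\end{equation}
Otherwise $\rho_j(Y_j)/(1+|\theta_j(Y_j)|)\to\infty$ for some $Y_j\in\overline\BB_R$. For any fixed $r$, the stack of size $r$ at $Y_j$ then eventually contains the level $\tau_*$. The corresponding sheets converge to a disc in $\Sigma$, which contains a neighborhood of the origin if $r$ is large. On these sheets $\rho_j\to\infty$, so they are disjoint from the sheets of the stack at $0$. This contradicts multiplicity one.

We may assume that the sets $\{(X,\theta_j(X),\rho_j(X))\}\subset\RR^{n+3}$ converge in the sense of Kuratowski to a closed set $\Gamma$. Define
\[
\rho(x,\tau)=\sup\{m:((x,0),\tau,m)\in\Gamma\},\qquad\sup\emptyset=0 .
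\]
By \eqref{linear}, $\rho$ is finite and upper semicontinuous. Each point $((x,0),\tau,m)\in\Gamma$ with $m>0$ gives a sequence of stacks. By \eqref{same} these are graphs $z=\varphi_j$, where $\varphi_j$ is defined near $(x,\tau)$ and tends to $0$. Two such sequences belonging to the same $(x,\tau)$ eventually agree near that point, by multiplicity one. So $\rho$ is locally the smooth limit given by Lemma \ref{stack}.

It follows that $\rho$ is continuous, and that it is a smooth solution of \eqref{flat} in $\{\rho>0\}$. By \eqref{blow}, $|\nabla\log\rho|^2+\rho_\tau^2\le4\rho^{-2s}$ there, and
\begin{equation}\label{nonconst}
\rho=1\quad\text{and}\quad|\nabla\rho|^2+\rho_\tau^2=1\qquad\text{at }(0,0).
\end{equation}
In particular, $\rho^s$ is uniformly Lipschitz in $x$ and $\rho^{1+s}$ is uniformly Lipschitz in $\tau$. This gives \eqref{growth}.

It remains to prove that $\rho(x_0,\tau_0)>0$ implies $\rho(\cdot,\tau_0)>0$, for then Theorem \ref{liouville} contradicts \eqref{nonconst}. Subtracting $\tau_0$ from $\theta_j$, we assume from now on that $\tau_0=0$.

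\medskip\noindent\emph{Step 5: the level sets are $O(\sqrt\ep)$ apart.}
Choose $\delta>0$ such that the stacks at $(x_0,0)$ are defined on $B_\delta(x_0)\times(-5\delta,5\delta)$. By \eqref{same} and nesting, $\{\theta_j>\tau\}\to E$ in $L^1_{\rm loc}$ for every $|\tau|\le4\delta$. Fix any $R\ge16$ with $B_\delta(x_0)\subset B_{R/4}$. In this step we drop the index $j$. Constants may depend on $R$, $\delta$ and the sequence, but not on $j$ or on the parameters $t,\lambda,i$ below.

We measure the height of a level set by
\[
H(x,\tau)=|\{z\in(-1,1):\theta(x,z)\le\tau\}|-1 .
\]
This function is nondecreasing in $\tau$. On the domain of any stack from Step 4, and for a.e.\ $\tau$, multiplicity one gives
\begin{equation}\label{Hphi}
H(\cdot,\tau)=\varphi(\cdot,\tau)\quad\text{outside a set of measure }o(1).
\end{equation}

With $M$ as in \eqref{linear}, let $q=\rho_j/(M(1+|\theta|))\le1$ and $Z=q^\ep\nu$. By \eqref{geom},
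\[
|Z|\le1,\qquad|\dv Z|\le M\sqrt\ep\qquad\text{in }\overline\BB_R .
\]
The divergence theorem in $\{\theta>\tau\}\cap\BB_R$ then gives $\int_{\{\theta=\tau\}\cap\BB_R}q^\ep\le C$.

For $|t|\le2\delta$ and $\lambda\ge\lambda_0:=\max\{2M,16\delta^{-2}\}$, let $F=F_{t,\lambda}$ minimize
\[
P(F;\BB_{R+1})+\lambda\sqrt\ep\,|F\triangle\{\theta>t\}|
\]
among the sets that agree with $\{\theta>t\}$ outside $\BB_R$. For $\tau\in(t,3\delta)$, put $G=\{\theta>\tau\}\setminus F$ and $m(\tau)=|G|/\sqrt\ep$. We compare $F$ with $F\cup G$, and then apply the divergence theorem to $Z$ in $G$. For a.e.\ $\tau$ this yields
\begin{align*}
\lambda\sqrt\ep\,|G|&\le\cH^n(\{\theta=\tau\}\setminus F)-\cH^n(\partial^*F\cap\{\theta>\tau\})\\
&\le\int_{\{\theta=\tau\}\setminus F}(1-q^\ep)\,d\cH^n+M\sqrt\ep\,|G| .
\end{align*}
Since $1-q^\ep\le\ep\log(1/q)$, we obtain
\[
\frac\lambda2\,m(\tau)\le\int_{\{\theta=\tau\}\setminus F}\min\big\{q^{-1},\,4q^{\frac{\ep-1}2}\big\}\,d\cH^n .
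\]
By the coarea formula, $\int_{\{\theta=\tau\}\setminus F}q^{-1}\le-Cm'(\tau)$. We use both entries of the minimum, the second with the Cauchy--Schwarz inequality, and get
\[
\lambda m+(\lambda m)^2\le-Cm' .
\]
Let $\sigma=\lambda^{-1/2}\le\delta/4$. The quadratic term gives $m(t+\sigma/2)\le C$, and then the linear term gives $m(t+\sigma)\le Ce^{-c\sqrt\lambda}$. The same argument applies to $-U$ and the complement of $F$. Thus
\begin{equation}\label{expo}
|\{\theta>t+\sigma\}\setminus F|+|F\cap\{\theta\le t-\sigma\}|\le C\sqrt\ep\,e^{-c\sqrt\lambda}.
\end{equation}

For fixed $t$ and $\lambda$, it follows that $F\to E$ in $L^1(\BB_R)$ as $j\to\infty$. The set $F$ satisfies the condition in (M2) with $\Lambda=\lambda\sqrt\ep$. So, for large $j$, we have $F=\{z>g_{t,\lambda}(x)\}$ in $B_{R/2}\times(-1,1)$, where $g_{t,\lambda}\to0$ in $C^1$ and $|\cM g_{t,\lambda}|\le\lambda\sqrt\ep$ in the weak sense. By \eqref{expo}, with norms in $L^1(B_{R/2})$,
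\begin{equation}\label{between}
\|(g_{t,\lambda}-H(\cdot,t+\sigma))_+\|+\|(H(\cdot,t-\sigma)-g_{t,\lambda})_+\|\le C\sqrt\ep\,e^{-c\sqrt\lambda}.
\end{equation}

Now set
\[
\lambda_i=4^i\lambda_0,\quad\sigma_i=\lambda_i^{-1/2},\quad t_0=2\delta,\quad t_{i+1}=t_i-\sigma_i-\sigma_{i+1},
\]
and $g_i^\pm=g_{\pm t_i,\lambda_i}$. Note that $t_i-\sigma_i\ge\delta$. By \eqref{between}, the positive parts of $g^+_{i+1}-g^+_i$ and $g^-_i-g^-_{i+1}$ have $L^1$ norms at most $C\sqrt\ep\,e^{-c2^i}$. Both differences solve uniformly elliptic equations in divergence form, with right-hand sides bounded by $C4^i\sqrt\ep$. The local maximum principle on balls of radius $4^{-i}$ gives
\[
\max\{g^+_{i+1}-g^+_i,\ g^-_i-g^-_{i+1}\}\le C\sqrt\ep\,\big(4^{ni}e^{-c2^i}+4^{-i}\big)\quad\text{in }B_{R/3}.
\]
In the same way, $g_0^--g_0^+\le C\sqrt\ep$ in $B_{R/3}$. By \eqref{between}, \eqref{Hphi} and \eqref{graph}, we also have $g_0^+-g_0^-\le C\sqrt\ep$ at some point of $B_\delta(x_0)$. Harnack's inequality then gives $|g_0^+-g_0^-|\le C\sqrt\ep$ in $B_{R/4}$.

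Summing these bounds, we find $L_0$ such that, for each $i$ and all large $j$,
\[
g_i^+\le g_0^++L_0\sqrt\ep,\qquad g_i^-\ge g_0^+-L_0\sqrt\ep\qquad\text{in }B_{R/4}.
\]
Define $h_j=(H-g_0^+)/\sqrt\ep$. We use \eqref{between} for $g_i^\pm$, and let $j\to\infty$ and then $i\to\infty$, to obtain
\begin{equation}\label{bounded}
(|h_j|-L_0)_+\to0\qquad\text{in }L^1\big(B_{R/4}\times(-\delta,\delta)\big).
\end{equation}

\medskip\noindent\emph{Step 6: positivity.}
By \eqref{bounded}, a subsequence of $h_j$ converges weakly in $L^1$ to a function $h$ with $|h|\le L_0$. We check conditions (ii) and (iii) of Lemma \ref{hopf}.

Let $\eta>0$. By the definition and the continuity of $\rho$, there is $d\in(0,1)$ such that, for large $j$,
\[
\rho_j(x,z)\le\rho(x,\theta_j(x,z))+\eta\quad\text{if }x\in B_{R/4},\ |z|<d,\ |\theta_j(x,z)|\le\delta .
\]
For $x$ outside a set of measure $o(1)$, the function $\theta_j(x,\cdot)$ takes every value of $[-\delta,\delta]$ on $(-d,d)$. Also $|\partial_z\theta_j|\le\rho_j/\sqrt{\ep_j}$. Thus $\partial_\tau h_j\ge1/(\rho+\eta)$ for these $x$, while $\partial_\tau h_j\ge0$ for all $x$. This gives (ii).

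Next suppose that $\rho$ is positive at $(x_1,\tau_1)$ and $(x_1,\tau_2)$. Let $\varphi_j^1,\varphi_j^2$ be the stacks at these points, and put
\[
D_j(x,\tau,\tau')=\ep_j^{-1/2}\big(\varphi_j^2(x,\tau')-\varphi_j^1(x,\tau)\big).
\]
By \eqref{Hphi}, $D_j=h_j(x,\tau')-h_j(x,\tau)$ outside a set of measure $o(1)$. By \eqref{graph},
\begin{gather*}
\partial_{\tau'}D_j\to\frac1{\rho(x,\tau')},\qquad\partial_\tau D_j\to-\frac1{\rho(x,\tau)},\\
\dv(a_j\nabla D_j)\to\rho_\tau(x,\tau')-\rho_\tau(x,\tau),
\end{gather*}
for some matrices $a_j\to I$, and all these convergences are smooth. For $\tau\ne\tau'$ the two sheets are disjoint, so $D_j(\cdot,\tau,\tau')$ does not change sign. By \eqref{bounded} and Harnack's inequality, $D_j$ is locally bounded. Hence it converges smoothly, and its limit is $D$. This gives (iii).

Lemma \ref{hopf} now shows that $\rho(\cdot,0)>0$ in $B_{R/4}$. Since $R$ is arbitrarily large, the proof is complete.
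\end{proof}

\section{Proof of Theorems \ref{schauder} and \ref{universal}}

\begin{proof}[Proof of Theorem \ref{schauder}]
Let $\gamma=k-1$ and $\gamma<\gamma'<k_n-1$. Take $p_0$ from Theorem \ref{curv} for $\gamma'$, and decrease it so that $(p_0-1)\gamma\le1$.

There are $\vartheta,\delta\in(0,\frac14)$ such that, for solutions in $B_1$,
\begin{equation}\label{improve}
|\nabla u|\le1,\quad|f|\le\delta,\quad|\nabla u(0)|\le\delta\quad\Longrightarrow\quad|\nabla u|\le\vartheta^\gamma\ \text{ in }B_\vartheta .
\end{equation}
Indeed, by the $C^{1,\beta}$ estimates of \cite{DiB,To}, any sequence of such solutions with $\delta\to0$ subconverges in $C^1_{\rm loc}$, modulo constants, to a $p$-harmonic $v$ with $\nabla v(0)=0$. Theorem \ref{curv} gives $|\nabla v|\le C\vartheta^{\gamma'}$ in $B_\vartheta$, and we fix $\vartheta$ so that $C\vartheta^{\gamma'}\le\vartheta^\gamma/2$.

By scaling and covering, it suffices to bound $\nabla u$ in $C^{\gamma}(B_1)$ when $|\nabla u|\le\delta$ and $\|f\|_{C^{k-2}}\le\delta$ in $B_2$. Fix $x\in B_1$. The functions $u_i(y)=\vartheta^{-ik}u(x+\vartheta^iy)$ solve
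\[
-\Delta_pu_i=\vartheta^{i(1-\gamma(p-1))}f(x+\vartheta^iy),
\]
and the right-hand sides have $C^{k-2}$ norms at most $\delta$. We apply \eqref{improve} as long as $|\nabla u_i(0)|\le\delta$.

If $\nabla u(x)=0$, the process never stops, and $|\nabla u(y)|\le C|x-y|^\gamma$. Otherwise it stops at an index $i$ with $|\nabla u_i(0)|>\delta$ and $|\nabla u_i|\le1$ in $B_1$. Then $\vartheta^i$ is comparable to $r(x):=|\nabla u(x)|^{1/\gamma}$. By the $C^{1,\beta}$ estimate, $|\nabla u_i|\ge\delta/2$ on a ball of fixed radius, where the classical Schauder estimates apply. Scaling back and writing $m=\lfloor k\rfloor$, we find
\begin{equation}\label{local}
|D^lu(x)|\le Cr(x)^{k-l}\quad(1\le l\le m),\qquad[D^mu]_{C^{k-m}(B_{cr(x)}(x))}\le C.
\end{equation}

We have $r(y)\le C|x-y|$ at every critical point $x$. Hence $u\in C^m$, and all its derivatives of orders $1$ to $m$ vanish on the critical set. If $|x-y|<c\max\{r(x),r(y)\}$, the second bound in \eqref{local} gives $|D^mu(x)-D^mu(y)|\le C|x-y|^{k-m}$. In the opposite case the first bound gives the same conclusion.
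\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Take $p_0\le\frac32$ from Theorem \ref{schauder} for one fixed $k\in(2,k_n)$. Let $v$ be $p$-harmonic in $Q_1$, and let $\mathcal E$ be the infimum on the right of \eqref{excess} with $R=1$. Summing the estimate of Lemma \ref{decay} over dyadic cubes centered at points of $Q_{1/2}$, we get $\operatorname{osc}_{Q_{1/2}}\nabla v\le C\mathcal E$.

Let $M=\sup_{Q_{1/2}}|\nabla v|$. Theorem \ref{schauder} gives $|D^2v|\le CM$ in $Q_{1/4}$. If $M\le2\operatorname{osc}_{Q_{1/2}}\nabla v$, this is at most $C\mathcal E$. Otherwise $|\nabla v|\ge M/2$ in $Q_{1/2}$. Then $w=v-v(0)-\nabla v(0)\cdot x$ solves
\[
\big(\delta_{il}+(p-2)\nu_i\nu_l\big)w_{il}=0
\]
with uniformly Lipschitz coefficients in $Q_{1/4}$, and $|w|\le C\mathcal E$. In both cases $|D^2v|\le C\mathcal E$ in $Q_{1/8}$. After scaling, this is \eqref{excess} with $\beta_0=1$.

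The potential estimate is \cite[Theorem 1.6]{NP} for the operator $\Delta_p$. It is proved there for all $\bar\alpha<\beta_0$, and $\beta_0$ enters that proof only through \eqref{excess}.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{sharp}]
Theorem \ref{schauder} gives $\liminf_{p\to1}k(n,p)\ge k_n$. It remains to show that $k(n,p)\le k$ for $p$ near $1$, whenever $n\ge8$ and $k_n<k<\frac72$. We construct a separable solution, as in \cite{Kr}, with the symmetry used in \cite{BDG}.

Write $\RR^n=\RR^{l+1}\times\RR^{m+1}$, where $l+m=n-2$ and $l,m\ge3$, and let $|x'|=r\cos\phi$, $|x''|=r\sin\phi$. Put $H(\phi)=m\cot\phi-l\tan\phi$. This function has a single zero $\phi_*\in(0,\frac\pi2)$, and $H'(\phi_*)=-2(n-2)$. We look for a solution of degree $d>0$ with
\[
u=\frac{r^d}d\,g\cos\psi,\qquad\nabla u=r^{d-1}g\,(\cos\psi\,e_r-\sin\psi\,e_\phi),
\]
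where $g>0$ and $\psi$ depend on $\phi$. These formulas are consistent if $g'/g=(\psi'-d)\tan\psi$. The equation $\Delta_pu=0$ then becomes $\psi'=F_d(\phi,\psi)$, where
\[
F_d=\frac{(n-1+\ep(d-1))\cos^2\psi-H\sin\psi\cos\psi+\ep d\sin^2\psi}{\cos^2\psi+\ep\sin^2\psi}.
\]
The difference $F_d-d$ contains the factor $\cos\psi$, so the equation for $g$ is regular. We want $\psi(0)=0$ and $\psi(\frac\pi2)=\pi$.

We first find a subsolution of the form $\Psi=\operatorname{arccot}(H/a)\in(0,\pi)$, where $a=a(\phi)>0$. For such a function,
\[
H\tan\Psi=a,\qquad\Psi'=\frac{a'H-aH'}{a^2+H^2}.
\]
We claim that $a$ can be chosen so that $a(\phi_*)=n-1-k$ and, for some $\delta>0$,
\begin{equation}\label{sub}
\Psi'\le n-1-a-\delta\qquad\text{on }(0,\tfrac\pi2).
\end{equation}
Consider first the constant $a=\frac{n-1}2$. Then
\begin{align*}
a^2+H^2+H'&=l(l-1)\tan^2\phi+m(m-1)\cot^2\phi-2lm-(n-2)+a^2\\
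&\ge2\sqrt{l(l-1)m(m-1)}-2lm-(n-2)+\tfrac14(n-1)^2>0 .
\end{align*}
The last expression equals $\frac14$ for $n=8$. For $n\ge9$ its positivity follows from $\sqrt{t(t-1)}\ge t-\frac35$, $t\ge3$. The left-hand side is comparable to $1+H^2$, so \eqref{sub} holds for this constant.

Next, for all $a\in[\frac{n-1}2,n-1-k]$ we have
\[
a(n-1-a)\ge k(n-1-k)>2(n-2)=-H'(\phi_*).
\]
We may therefore raise $a$ to $n-1-k$ in a small neighborhood of $\phi_*$, using a logarithmic cutoff so that $|a'H|$ is as small as we wish. This proves the claim.

By \eqref{sub},
\[
(\cos^2\Psi+\ep\sin^2\Psi)\big(F_k(\phi,\Psi)-\Psi'\big)\ge\delta\cos^2\Psi+\ep(k-\Psi')\sin^2\Psi .
\]
Near $\phi_*$ we have $\Psi'<k$, and away from $\phi_*$ the function $\cos^2\Psi$ is bounded below. So $\Psi'<F_k(\phi,\Psi)$ for all small $\ep$.

Near $(0,0)$ the differential equation has the form
\[
\psi'=-\frac m\phi\,\psi\,(1+O(\psi^2))+O(1).
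\]
By the contraction principle it has a unique solution $\psi_d^-=O(\phi)$, which depends continuously on $d\ge0$. Similarly there is a solution $\psi_d^+=\pi+O(\frac\pi2-\phi)$. Both extend to $(0,\frac\pi2)$. For $d=0$ the constant $\frac\pi2$ is a solution, so $\psi_0^-<\frac\pi2<\psi_0^+$. For $d=k$, comparison gives $\psi_k^-\ge\Psi\ge\psi_k^+$. Here we use that $F_k$ is decreasing in $\psi$ near $(0,0)$ and increasing in $\psi$ near $(\frac\pi2,\pi)$. Hence $\psi_d^-=\psi_d^+$ for some $d\in(0,k]$.

The corresponding function $u$ is $C^1$ outside the origin and is $p$-harmonic where $x'\ne0$ and $x''\ne0$. Since $|\nabla u|\le Cr^{d-1}$ and the two exceptional subspaces have codimension at least $4$, a cutoff argument shows that $u$ is $p$-harmonic in $\RR^n$.

Suppose that $u\in C^{k'}$ near the origin for some $k'>k$. By homogeneity, $u$ is then a polynomial of degree $d<4$. By its symmetry and its signs on the two subspaces, $u=c_1|x'|^2-c_2|x''|^2$ with $c_1,c_2>0$. But then $\Delta u$ is constant, while $\nu\cdot D^2u\,\nu$ takes both values $2c_1$ and $-2c_2$. Such a function is not $p$-harmonic for $p\ne2$. Thus $k(n,p)\le k$.
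\end{proof}

\begin{remark}
The number $p_0$ comes from a compactness argument, and we have no explicit value for it. We do not know whether $p$-harmonic functions in dimension $n\ge3$ are of class $C^2$ in the whole range $1<p<2$.
\end{remark}

\end{document}
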